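\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{fullpage}
\newtheorem{theom}{Theorem}
\newtheorem{lem}{Lemma}[subsection]
\newtheorem{prop}{Proposition}[subsection]
\newcommand{\C}{\mathbb{C}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\ka}{\mathfrak{a}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\pf}{\noindent\underline{Proof}: }
\title{Gan--Gross--Prasad multiplicities in whole Arthur packets of unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The Gan--Gross--Prasad multiplicities in a tempered $L$-packet of a pair of $p$-adic unitary groups add up to one. Gan, Gross and Prasad asked what happens in a whole Arthur packet. We answer this for all co-tempered parameters, in particular for all unramified ones. We list the members of non-zero multiplicity; their number is a power of $2$ times a product of Fibonacci numbers. We also answer it for Vogan's microlocal packets when one parameter is arbitrary and is the descent of the other. The sum is then the cardinality of the smaller packet. Finally, we prove that the Aubert duals of any two irreducible representations with non-zero multiplicity satisfy a relevance condition.
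\end{abstract}

\bigskip
\noindent\textbf{Introduction}

\vspace{4mm}

Throughout, $E/F$ is a quadratic extension of $p$-adic fields, $D$ is a fixed hermitian line over $E$, and $n_1>n_2\geqslant 0$ are integers of opposite parity. Call two hermitian spaces $W_1,W_2$ \emph{compatible} if $W_1$ and $W_2\oplus D$ are Witt equivalent. When their dimensions are $n_1,n_2$, the group $U(W_1)$ contains a Bessel subgroup $U(W_2)N$, where $N$ is unipotent and carries a generic character $\chi$. For irreducible representations $\pi$ of $U(W_1)$ and $\sigma$ of $U(W_2)$, let $m(\pi,\sigma)$ be the dimension of the space of linear maps $l:\pi\to\sigma$ such that
$$l\circ\pi(hn)=\chi(n)\,\sigma(h)\circ l\qquad (h\in U(W_2),\ n\in N).$$
It is $0$ or $1$ ([AGRS], [GGP1]), and we call the pair \emph{distinguished} when it is $1$. We put $m(\pi,\sigma)=0$ if the spaces are not compatible.

Let $\psi_1,\psi_2$ be Arthur parameters of dimensions $n_1,n_2$. They are sums of representations $\rho\boxtimes S_a\boxtimes S_b$ of $W_E\times SL_2\times SL_2$, where $S_a$ is irreducible of dimension $a$ and the last factor is Arthur's $SL_2$. Their packets $\Pi_{\psi_1},\Pi_{\psi_2}$ are taken over all hermitian spaces of the given dimensions. We study
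$$m(\psi_1,\psi_2)=\sum_{(\pi,\sigma)\in\Pi_{\psi_1}\times\Pi_{\psi_2}}m(\pi,\sigma).$$
For tempered parameters Beuzart-Plessis proved that this sum is $1$ [BP1], and then identified the distinguished pair by root numbers [BP2]. Gan, Gross and Prasad [GGP2] call $(\psi_1,\psi_2)$ \emph{relevant} if, after discarding some summands with $b=1$, the summands of $\psi_1$ and $\psi_2$ can be matched in pairs $\rho\boxtimes S_a\boxtimes S_b$, $\rho\boxtimes S_a\boxtimes S_{b\pm1}$. Chen, Chong and Wang [CCW] recently showed, assuming some expected properties of packets, that for a relevant pair the $L$-packet inside $\Pi_{\psi_1}\times\Pi_{\psi_2}$ has exactly one distinguished member.

The other members also occur in automorphic forms, and they can be distinguished. The introduction of [GGP2] asks for the value of $m(\psi_1,\psi_2)$ and for the members that contribute, and says that no precise prediction had been found. Boisseau raises the same question for unramified parameters in relative Langlands duality ([Bo], Remark 1.6). We answer it for two families of parameters. The general case remains open.

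A parameter is \emph{co-tempered} if $a=1$ in every summand. Its packet consists of the Aubert duals of the members of a tempered $L$-packet ([Mok], [KMSW], [AGIKMS]), and this is the description we use. Suppose that $\psi_1,\psi_2$ are co-tempered, and fix a conjugate self-dual $\rho$. Exactly one of the two parameters has the same sign as $\rho\boxtimes S_1\boxtimes S_b$. Let $m_b$ be the multiplicity of this representation in that parameter, and put
$$d_k=m_{k+1}-m_{k+2}+m_{k+3}-\cdots\qquad(k\geqslant0),$$
$$I_\rho=\{k\geqslant 0:\ d_k \text{ is even and positive},\ d_{k+1}>0,\ \text{and } k=0 \text{ or } d_{k-1}>0\}.$$
Call a set of integers \emph{sparse} if no two of its elements are consecutive. Lusztig's classification labels the members of $\Pi_{\psi_1}\times\Pi_{\psi_2}$ by families of signs $e_b=e_{\rho,b}$, one for each $\rho$ and each $b\geqslant1$ with $m_b>0$. The conventions are fixed in 6.1. Put $e_0=1$.

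\begin{theom}
Let $(\psi_1,\psi_2)$ be a relevant pair of co-tempered parameters. The member labelled $e$ is distinguished if and only if, for every $\rho$, the set $\{k\geqslant0: d_k>0,\ e_ke_{k+1}=-1\}$ is a sparse subset of $I_\rho$. Consequently
$$m(\psi_1,\psi_2)=\prod_\rho 2^{\,\#\{b\geqslant1\,:\,m_b>0\}-\#\{k\geqslant0\,:\,d_k>0\}}\cdot\#\{\text{sparse subsets of }I_\rho\}.$$
\end{theom}

The last factor is a product of Fibonacci numbers. For discrete parameters the sum is $2^r$, where $r$ is the number of matched pairs. For $U(7)\times U(6)$, with $\rho$ trivial, $\psi_1=S_3\oplus 4S_1$ and $\psi_2=3S_2$, it is $3$. The proof also shows that the sum is $0$ for co-tempered pairs that are not relevant, a result of [CCW].

In the second family the integers $a$ are arbitrary. It is the shape of parameter met in the descent method (see [JZ]). Here we use Vogan's microlocal packets, recalled in 8.1. Vogan conjectured that they coincide with Arthur's; see [V], [CFMMX] and, for recent work, [C+].

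\begin{theom}
Let $\psi_2=\bigoplus_i\rho_i\boxtimes S_{a_i}\boxtimes S_{b_i}$ be any Arthur parameter and let $\psi_1=\bigoplus_i\rho_i\boxtimes S_{a_i}\boxtimes S_{b_i+1}\oplus\varphi$ with $\varphi$ tempered. For the microlocal packets one has
$$m(\psi_1,\psi_2)=|\Pi_{\psi_2}|.$$
\end{theom}

The distinguished pairs are described in 8.2. Our last result holds for all irreducible representations. Write $\rho[x,y]$ for the Weil--Deligne representation attached to the segment $\rho\nu^x,\ldots,\rho\nu^y$, where $\nu=|\cdot|_E$. It is zero if $y=x-1$.

\begin{theom}
If $(\pi,\sigma)$ is distinguished, the $L$-parameters of the Aubert duals of $\pi$ and $\sigma$ can be written $\bigoplus_i\rho_i[x_i,y_i]$ and $\bigoplus_i\rho_i[x'_i,y'_i]$ with $|x_i-x'_i|=|y_i-y'_i|=1/2$ for all $i$.
\end{theom}

Here is the idea of the proof. Yun observed that relevance means that a fibre of a moment map $\mu$ is non-empty ([GGP2], Section 4). This fibre is the fixed locus in a Slodowy slice considered in [BZSV] and [Bo]. We show that, in the co-tempered case, the distinguished members are counted by the \emph{pure cohomology} of this fibre. The power of $2$ counts its connected components, and the sparse sets index monomials in Euler classes. The link with representations goes through two modules over a graded Hecke algebra: the Bessel coinvariants of the principal series, and an equivariant homology group built from $\mu$. We prove that four properties determine such a module, and check them on both sides. The root numbers enter only through the tempered theorem of [BP1] and [BP2].

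Section 1 fixes the notation and recalls what we need on parameters and Hecke algebras. Section 2 states the four properties and proves the uniqueness statement.

Section 3 checks these properties for the coinvariants. Section 4 introduces the moment map and computes the cohomology of its generic fibre. Section 5 checks the properties for equivariant homology.

Section 6 deduces a formula for the multiplicity, and Theorem 3. Theorems 1 and 2 are proved in Sections 7 and 8.

\section{Groups, parameters, Hecke algebras}

\subsection{Coinvariants}

We write $\times$ and $\rtimes$ for normalized parabolic induction. For a representation $\theta$ of $GL_d(E)$, let $\bar\theta$ be its Galois conjugate, $\theta^*=\bar\theta^\vee$, and $\theta^{(k)}$ its $k$-th derivative [BZ]. ``Self-dual'' will mean $\theta\simeq\theta^*$. Let $\sigma\mapsto\sigma^\dagger$ be the functor of [MVW]. It is exact and covariant, it sends an irreducible representation to its contragredient, and $(\theta\rtimes\sigma)^\dagger=\bar\theta\rtimes\sigma^\dagger$.

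The dimensions of $W_1$ and $W_2$ will vary, but their parities stay fixed. In a compatible pair the smaller space, whichever it is, embeds in the larger one and defines a Bessel subgroup. For smooth representations $\pi,\sigma$ let $\q(\pi,\sigma)$ be the space of twisted coinvariants of $\pi\otimes\sigma^\dagger$ under this subgroup. This functor is right exact. For irreducible representations its dimension is $m(\pi,\sigma)\leqslant 1$.

\subsection{Langlands parameters}

We use the local Langlands correspondence of [Mok] and [KMSW], and identify a supercuspidal representation of $GL_d(E)$ with its parameter. For self-dual $\rho$, say that $\rho\boxtimes S_b$ has \emph{colour} $c\in\{1,2\}$ if its sign is $(-1)^{n_c-1}$. The colour alternates with $b$. An irreducible representation of $U(W_c)$ attaches a sign $\eta$ to each summand of colour $c$ of its parameter. When $\rho\boxtimes S_0$ has colour $c$, we count it as a summand with sign $1$. We need two results of M{\oe}glin [Moe].

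\vspace{2mm}
(1) A representation $\pi_0$ of $U(W_c)$ is supercuspidal if and only if its parameter is a multiplicity-free sum of summands of colour $c$ and, whenever $\rho\boxtimes S_b$ occurs with $b\geqslant2$, the summand $\rho\boxtimes S_{b-2}$ occurs with the opposite sign.

\vspace{2mm}
(2) For such a $\pi_0$ and self-dual $\rho$, let $b$ be maximal such that $\rho\boxtimes S_b$ occurs ($b=-1$ if there is none). For $x\geqslant0$, $\rho\nu^x\rtimes\pi_0$ is reducible only at $x=k_{c,\rho}:=(b+1)/2$. If $b\geqslant 0$ it then has length two, and its subrepresentation is the discrete series obtained by replacing $\rho\boxtimes S_b$ by $\rho\boxtimes S_{b+2}$ with the same sign.

\vspace{2mm}
We use the tempered theorem in the following form.

\vspace{2mm}
(3) A pair of tempered $L$-packets contains exactly one distinguished pair. If $\rho\boxtimes S_a$ and $\rho\boxtimes S_{a'}$, with $a<a'$, are summands of colour $c$ of the $c$-th parameter, then for this pair $\eta(\rho\boxtimes S_a)\eta(\rho\boxtimes S_{a'})=(-1)^r$. Here $r$ is the number of summands $\rho\boxtimes S_b$ of the other parameter with $a<b<a'$.

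\vspace{2mm}
Indeed, by [BP2] the signs are root numbers of tensor products. By the Clebsch--Gordan rule, the ratio of the root numbers of $(\rho\boxtimes S_{a+2})\otimes(\rho'\boxtimes S_b)^\vee$ and $(\rho\boxtimes S_{a})\otimes(\rho'\boxtimes S_b)^\vee$, for summands of opposite colours, is $-1$ if $(\rho',b)=(\rho,a+1)$ and $1$ otherwise.

Let $t=(t_\rho)$ be a finitely supported family of non-negative integers indexed by the self-dual $\rho$. Let $\varphi^t_c$ be the sum of the $\rho\boxtimes S_b$ of colour $c$ with $b\leqslant t_\rho$. We only consider those $t$ for which $\dim\varphi_c^t\equiv n_c \bmod 2$.

\begin{lem}
A distinguished supercuspidal pair has parameters $(\varphi^t_1,\varphi^t_2)$ for some $t$. Conversely, the distinguished pair with these parameters is supercuspidal, and for it $\{k_{1,\rho},k_{2,\rho}\}=\{t_\rho/2,(t_\rho+1)/2\}$.
\end{lem}

\pf If $\rho\boxtimes S_b$ occurs in one parameter and $b\geqslant2$, then (1) and (3) force $\rho\boxtimes S_{b-1}$ to occur in the other. This gives the first assertion. For $\varphi^t$, the signs given by (3) alternate as in (1), and (2) gives the numbers $k_{c,\rho}$. $\blacksquare$

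\subsection{Words and Hecke algebras}

Fix a totally ordered set $\mathcal R$ of representatives of the unitary supercuspidal representations of the groups $GL_d(E)$ modulo $\rho\sim\rho^*$. A \emph{letter} is a triple $j=(c,\rho,x)\in\{1,2\}\times\mathcal R\times\mathbb R$. It has colour $c$ and stands for $\rho\nu^x$. Put
$$j^+=(3-c,\rho,x+1/2),\qquad -j=(c,\rho,-x),$$
the second only for self-dual $\rho$. A \emph{word} $\bi=(\bi_1,\bi_2)$ is a pair of finite sequences of letters, of colours $1$ and $2$, in each of which $\rho$ is non-decreasing. Attach a variable $X_p$ to each position $p$ of $\bi$.

There are two kinds of simple reflections $s$. One exchanges two consecutive letters with the same $(c,\rho)$; then we put $\alpha_s=X_p-X_{p+1}$ and $k_s=1$. The other changes the sign of the last letter with a given $(c,\rho)$, for $\rho$ self-dual; then $\alpha_s=X_p$ and $k_s=k_{c,\rho}$. They generate a Weyl group $\cW$. The graded Hecke algebra $\mathbb H=\C[X]\otimes\C[\cW]$ is defined by
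$$fs-s\,s(f)=k_s\,(f-s(f))/\alpha_s\qquad(f\in\C[X]).$$

An orbit $\ka$ of words is a central character of $\mathbb H$. The completion $\mathbb H_\ka$ contains $\bigoplus_{\bi\in\ka}R_\bi$, where $R_\bi=\C[[z_p]]$ and $z_p=X_p-x_p$. Over the fraction field of its centre, $\mathbb H_\ka$ is the crossed product of $\bigoplus\mathrm{Frac}\,R_\bi$ with $\cW$, a matrix algebra of size $|\cW|$. If $s\bi\neq\bi$, the $s$-semilinear elements going from $\bi$ to $s\bi$ are the multiples of $\tau_s=s-k_s/\alpha_s$, and $\tau_s^2=1-k_s^2/\alpha_s^2$. If $s\bi=\bi$, put $\tau_s=\alpha_ss-k_s$ when $k_s\ne0$ and $\tau_s=s$ when $k_s=0$. This element is $s$-semilinear and invertible.

Let $(\pi_0,\sigma_0)$ be a supercuspidal pair, with its numbers $k_{c,\rho}$. Let $I(\bi)$ be the representation of $U(W_1)\times U(W_2)$ over $R_\bi$ induced from the $\rho_p\nu^{x_p+z_p}$, in the order of the word, and from $\pi_0\otimes\sigma_0$. By second adjointness, the $I(\bi)$, $\bi\in\ka$, are projective generators of the pro-category of finite length representations with this cuspidal support.

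\vspace{2mm}
(1) The algebra $A_\ka=\mathrm{End}(\bigoplus_{\bi\in\ka} I(\bi))$ is isomorphic to $\mathbb H_\ka$, by an isomorphism that is the identity on each $R_\bi$.

\vspace{2mm}
This is the description of the blocks by affine Hecke algebras ([H], [AMS]), followed by Lusztig's reduction theorems [L1].

\section{A uniqueness statement}

\subsection{Four properties}

Fix $t$ and the numbers $k_{c,\rho}$ of Lemma 1.2.1. Call a letter $j$ \emph{initial} for $\ka$ if its $\rho$ is the smallest one occurring in $\ka$ and if $j$ begins one of the two sequences of some word of $\ka$. These words are written $j\bi'$, with $\bi'$ in a shorter orbit $\ka'$. Let $1_j$ be the sum of their idempotents, and $z$ the variable of the position of $j$.

Suppose given algebras $A_\ka\simeq\mathbb H_\ka$ and homomorphisms $A_{\ka'}[[z]]\to1_jA_\ka1_j$, all compatible with the rings $R_\bi$. We consider families of $A_\ka$-modules $Q_\ka=\bigoplus_{\bi\in\ka}Q(\bi)$, with $Q(\bi)$ finitely generated over $R_\bi$, that have the following properties.

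\begin{enumerate}
\item[(Q1)] $Q(\emptyset)=\C$.
\item[(Q2)] For each initial letter $j$ there is an exact sequence of $A_{\ka'}[[z]]$-modules
$$Q_{\ka'}[[z]]\to 1_jQ_\ka\to T\to0$$
in which $T$ is generated by $1_{j^+}T$. Moreover $T(\bi')$ has a filtration with graded pieces $Q(\bi'\setminus p)[[z,z_p]]/(z\mp z_p)$, one for each position $p$ and each sign such that the letter at $p$ is $\pm j^+$.
\item[(Q3)] $Q(\bi)$ has rank one. Its localization at $(z_p\pm z_{p'})$ is free when $p,p'$ have different colours.
\item[(Q4)] Suppose that $\alpha_s(\bi)=-k_s\neq0$. Put $\delta=1$ if $s$ is a sign change with $2k_s=t_\rho$, and $\delta=0$ otherwise. After localization at the hyperplanes $\alpha_s=\pm k_s$, some $s$-semilinear element of $A_\ka$ maps $Q(\bi)$ onto $Q(s\bi)$ if $\delta=0$, and $Q(s\bi)$ onto $Q(\bi)$ if $\delta=1$.
\end{enumerate}

A \emph{shuffle} $w$ of $\bi$ is an interleaving of $\bi_1$ and $\bi_2$ in which $\rho$ is still non-decreasing. Start from $1\in Q(\emptyset)$ and apply the first map of (Q2) for each letter of $w$, from the last to the first. This gives an element $f_w\in Q(\bi)$. Let $\Delta_w$ be the product of all the linear forms $z\mp z_p$ that occur in these steps. It depends only on $w$.

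\begin{lem}
Assume (Q1)--(Q3). Then $Q(\bi)$ is torsion-free, its reflexive hull is $\Gamma(\bi)=R_\bi\Delta_w^{-1}f_w$ for every shuffle $w$, and the $f_w$ generate the $A_\ka$-module $Q_\ka$.
\end{lem}

\pf We use induction on the length of the words. In (Q2), $Q(\bi')[[z]]$ is torsion-free of rank one, $T(\bi')$ is torsion, and $Q(j\bi')$ has rank one. So the first map is injective and the torsion submodule of $Q(j\bi')$ embeds in $T(\bi')$. Each graded piece of $T(\bi')$ is torsion-free of rank one over $R_{j\bi'}/(z\mp z_p)$. The associated primes of the torsion submodule are therefore among the $(z\mp z_p)$, and (Q3) shows that it is zero. Adding lengths at the primes of height one, we see that the divisor of $Q(\bi)/R_\bi f_w$ is that of $\Delta_w$. This gives $\Gamma(\bi)$.

Suppose that a simple quotient $S$ of $Q_\ka$ kills all the $f_w$. Among the initial letters with $1_jS\neq0$, choose $j$ with maximal exponent. Then $1_{j^+}S=0$. By induction, the surjection $1_jQ_\ka\to1_jS$ kills the image of $Q_{\ka'}[[z]]$, so it factors through $T$. But $T$ is generated by $1_{j^+}T$, which maps to zero. This is a contradiction. $\blacksquare$

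\subsection{Uniqueness}

If $s$ is a sign change with $k_s=0$, then $s\mapsto-s$ defines an automorphism of $\mathbb H$ fixing the other generators. We call a product of these a \emph{sign automorphism}.

\begin{prop}
Let $(A_\ka,Q_\ka)$ and $(A'_\ka,Q'_\ka)$ be two families satisfying (Q1)--(Q4). For each $\ka$, the $\mathbb H_\ka$-module $Q'_\ka$ is isomorphic to the twist of $Q_\ka$ by a sign automorphism.
\end{prop}

\pf Over the fraction field of the centre, both modules become the simple module of a matrix algebra. Identify them there, and write $\Gamma'(\bi)=h_\bi\Gamma(\bi)$ with $h_\bi\in\mathrm{Frac}\,R_\bi$.

\vspace{2mm}
(1) The divisor of $h=(h_\bi)$ is $\cW$-invariant.
\vspace{2mm}

It suffices to see that $\tau_s$ vanishes to the same order on $\Gamma$ and on $\Gamma'$ along each prime divisor. It is invertible except along a hyperplane $\alpha_s=\pm k_s\ne0$. There $\tau_s^2$ has a simple zero, so the orders in the two directions between $\bi$ and $s\bi$ are $0$ and $1$. Property (Q4) says which is which.

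By (1) we may choose $h_\bi$ to be an eigenvector of the stabilizer of $\bi$, say with character $\epsilon$. This stabilizer is generated by reflections. For such a reflection $r$ one has $\epsilon(r)=(-1)^v$, where $v$ is the order of $h_\bi$ along the hyperplane of $r$.

\vspace{2mm}
(2) If $r$ is conjugate in $\cW$ to a simple reflection $s$ with $k_s\neq0$, then $v$ is even.
\vspace{2mm}

By (1) we may change $\bi$ and assume that $r=s$. Localize at $(\alpha_s)$. Then $\tau_s=\alpha_ss-k_s$ acts by $-k_s$ on both $Q(\bi)/\alpha_s$ and $Q'(\bi)/\alpha_s$. But $Q'(\bi)=\alpha_s^vQ(\bi)$, and $\tau_s$ anticommutes with $\alpha_s$. This proves (2).

So $\epsilon$ extends to a character of $\cW$ that is trivial on the $s$ with $k_s\neq0$, and we may choose the other components of $h$ so that $h$ transforms by $\epsilon$. Conjugation by $h$ is then the sign automorphism $s\mapsto\epsilon(s)s$. After replacing $Q'_\ka$ by $h^{-1}Q'_\ka$ we have $\Gamma'=\Gamma$. By Lemma 2.1.1, $f'_w$ is a unit multiple of $f_w$ for every $w$, and these elements generate the two modules. $\blacksquare$

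\section{Induction and coinvariants}

\subsection{A filtration}

The following lemma is a functorial form of the arguments of [BP1], Section 15, which go back to [GGP1] and [MW]. Let $r_k$ denote the Jacquet functor for the stabilizer of an isotropic subspace of dimension $k$.

\begin{lem}
Let $\theta$ be a representation of $GL_d(E)$, and let $\pi,\sigma$ be representations of the unitary groups of a compatible pair, all finitely generated.

(i) Suppose that $\theta$ has finite length, and that for no $\varrho$ in its cuspidal support does $\varrho\nu^{1/2}$ or its conjugate dual occur in the cuspidal support of $\sigma$. If $\sigma$ has infinite length, suppose the same for all unramified twists of $\varrho$. Then $\q(\theta\rtimes\pi,\sigma)\simeq\theta^{(d)}\otimes\q(\pi,\sigma)$.

(ii) Suppose that $\theta$ is supercuspidal, and define $J_\theta\sigma$ by $(J_\theta\sigma)^\dagger=(\nu^{1/2}\theta\otimes r_d(\sigma^\dagger))_{GL_d(E)}$. There is an exact sequence
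$$\theta^{(d)}\otimes\q(\pi,\sigma)\to\q(\theta\rtimes\pi,\sigma)\to\q(\pi,J_\theta\sigma)\to0.$$
Both statements are functorial, and both hold with the roles of $\pi$ and $\sigma$ exchanged.
\end{lem}

\pf Let $N_1,N_2$ be the dimensions of the spaces of $\theta\rtimes\pi$ and $\sigma$. Assume first that $N_1=N_2+1$. By [BP1], 15.1 (see also [MW], 1.4), the restriction of $\theta\rtimes\pi$ to $U(W_2)$ has a functorial filtration with quotients $\nu^{1/2}\theta^{(k)}\rtimes\pi_k$, for $k=d,\ldots,0$. The top one is $k=0$, and $\pi_0$ here denotes the restriction of $\pi$. For $k\geqslant1$, $\pi_k$ is compactly induced from $\pi$ on a Bessel subgroup. By Frobenius reciprocity, the homology of the $k$-th quotient tensored with $\sigma^\dagger$ is the homology of a Levi subgroup in $\nu^{1/2}\theta^{(k)}\otimes\pi_k\otimes r_{d-k}(\sigma^\dagger)$. For $k=d$ the coinvariants are $\theta^{(d)}\otimes\q(\pi,\sigma)$. In case (i) all the homology vanishes for $k<d$, by the action of the Bernstein centre of $GL_{d-k}(E)$. In case (ii) only $k=0$ and $k=d$ occur. This proves the lemma when $N_1=N_2+1$.

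Next, let $\theta$ be an irreducible supercuspidal representation whose inertial class is unrelated to $\sigma$. We prove (i) for it by induction on $N_1$. Below, $\varrho$ is a supercuspidal representation of suitable dimension whose inertial class is unrelated to all the other data. If $N_1<N_2+1$, apply the first case to $\varrho$ and to $\varrho\times\theta$. If $N_1>N_2+1$, choose $\varrho$ so that the space of $\varrho\rtimes\sigma$ has dimension $N_1-1$. The two previous cases and the induction hypothesis give
$$\q(\theta\rtimes\pi,\sigma)\simeq\q(\theta\rtimes\pi,\varrho\rtimes\sigma)\simeq\q(\pi,\varrho\rtimes\sigma)\simeq\q(\pi,\sigma).$$
In general we may therefore replace $\pi$ by $\varrho\rtimes\pi$, or $\sigma$ by $\varrho\rtimes\sigma$, so as to reach $N_1=N_2+1$. Induction by $\varrho$ commutes with induction by $\theta$ and with $J_\theta$. $\blacksquare$

\subsection{The module of coinvariants}

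Fix a supercuspidal pair $(\pi_0,\sigma_0)$ on compatible spaces. Let $\mathbb T$ be the torus of unramified twists of the letters of $\bi$, and $O=\C[\mathbb T]$. Let $I^O(\bi)$ be the universal induced representation over $O$. It is projective. Put $Q^O(\bi)=\q(I^O(\bi))$.

Apply Lemma 3.1.1(ii) with $\theta$ the universal twist of an initial letter $j$. The functor $J_\theta$ is exact. By the geometric lemma, it sends $I^O(\bi')$ to a representation filtered by the $I^O(\bi'\setminus p)$, each tensored with the functions on a reduced divisor. Near $1\in\mathbb T$ these divisors are the $z=\pm z_p$, where the letter at $p$ is $\pm j^+$. The filtration splits over the unitary groups, by projectivity, so $\q$ preserves it.

By induction $Q^O(\bi)$ is finitely generated over $O$, and it is zero if $m(\pi_0,\sigma_0)=0$. Let $Q(\bi)$ be its completion at $1$, that is, the value of $\q$ on the pro-object $I(\bi)$. Then $Q_\ka$ is an $A_\ka$-module. Since $\q$ is right exact, we have:

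\vspace{2mm}
(1) Let $\pi\otimes\sigma$ be irreducible with this cuspidal support, and let $S$ be the simple $A_\ka$-module dual to $\Hom(\bigoplus I(\bi),\pi\otimes\sigma)$. Then $m(\pi,\sigma)=\dim\Hom_{A_\ka}(Q_\ka,S)$. In particular $m(\pi,\sigma)=0$ unless $(\pi_0,\sigma_0)$ is distinguished.

\begin{prop}
If $(\pi_0,\sigma_0)$ is distinguished, the modules $Q_\ka$ satisfy (Q1)--(Q4).
\end{prop}

\pf (Q1) is clear. We have just obtained the sequence and the filtration in (Q2). Say that $j$ has colour $1$. A simple quotient of $T$ corresponds to an irreducible pair $(\pi',\sigma)$ with $J_j\sigma\neq0$. Then $\sigma$ is a quotient of a representation induced from $j^+$, so $1_{j^+}$ does not kill this simple module. Hence $1_{j^+}T$ generates $T$.

By Lemma 3.1.1(i), the fibre of $Q^O(\bi)$ at a general point of $\mathbb T$ has dimension one. Suppose that $p,p'$ have different colours. At a general point of the subtorus $z_p=\pm z_{p'}$ the induced representation is irreducible, so the fibre has dimension at most one. The localization is thus cyclic of rank one, hence free. This proves (Q3).

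For (Q4) we use the standard intertwining operators between $I^O(\bi)$ and $I^O(s\bi)$. They are regular near $1$, because $s\bi\ne\bi$. By Nakayama's lemma, it suffices to show that $\q$ kills the cokernel of the appropriate one at a general point of the divisor.

If $s$ is a transposition, the operator from $\bi$ to $s\bi$ is induced from $\rho\nu^x\times\rho\nu^{x+1}\to\rho\nu^{x+1}\times\rho\nu^x$. Its cokernel has no Whittaker model, and Lemma 3.1.1(i) gives the result.

Let $s$ be a sign change, say of colour $1$. Let $\pi_d$ be the discrete series in $\rho\nu^{k_s}\rtimes\pi_0$ and $\pi_L$ the Langlands quotient. The cokernel is induced from $\pi_L$ for the operator from $\bi$ to $s\bi$, and from $\pi_d$ for the opposite one. Lemma 3.1.1(i) removes the other letters. The functor $\q(-,\sigma_0)$ is exact, since $\sigma_0$ is projective and we may assume that the first space is the larger. So exactly one of $(\pi_d,\sigma_0)$ and $(\pi_L,\sigma_0)$ is distinguished. It remains to prove

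\vspace{2mm}
(2) $(\pi_d,\sigma_0)$ is distinguished if and only if $2k_s=t_\rho+1$.
\vspace{2mm}

Write $t=t_\rho$. If $2k_s=t$, the parameter of $\pi_d$ has $\rho\boxtimes S_{t+1}$ in place of $\rho\boxtimes S_{t-1}$. For $t\geqslant2$, 1.2(3) would give equal signs to $\rho\boxtimes S_t$ and $\rho\boxtimes S_{t-2}$, which is false for $\sigma_0$. For $t=1$ it would give the sign $-1$ to $\rho\boxtimes S_2$, which is false for $\pi_d$.

If $2k_s=t+1$, the parameter of $\pi_d$ has $\rho\boxtimes S_{t+2}$ in place of $\rho\boxtimes S_t$. By 1.2(1)--(3), the distinguished pair with these parameters is contained in $(\rho\nu^{k_s}\rtimes\pi_0')\otimes\sigma'_0$, for some supercuspidal pair $(\pi'_0,\sigma'_0)$ with the parameters of $(\pi_0,\sigma_0)$. That supercuspidal pair is distinguished by (1), so it is $(\pi_0,\sigma_0)$. $\blacksquare$

\section{The moment map}

\subsection{Graded spaces}

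Let $\lambda_1,\lambda_2$ be infinitesimal parameters, viewed as semisimple representations of $W_E$. For $\rho\in\mathcal R$ put
$$M_{c,\rho}=\bigoplus_{x\in\mathbb R}M_{c,\rho}[x],\qquad M_{c,\rho}[x]=\Hom_{W_E}(\rho\nu^x,\lambda_c).$$
If $\rho$ is self-dual, $M_{c,\rho}$ has a non-degenerate form pairing the degrees $x$ and $-x$. It is symmetric if $\rho\boxtimes S_1$ has colour $c$, and alternating otherwise. For the other $\rho$ there is no form, and all conditions below that involve forms are void. Put $M_c=\bigoplus_\rho M_{c,\rho}$ and $M=M_1\oplus M_2$. All endomorphisms will respect the index $\rho$.

Let $H_c$ be the group of graded isometries of $M_c$, and $\cV_c$ the space of its skew-adjoint endomorphisms of degree $1$. Put $H=H_1\times H_2$ and $\cV=\cV_1\times\cV_2$. Let $\cU$ be the space of endomorphisms $u$ of $M$ of degree $1/2$ that exchange $M_1$ and $M_2$ and satisfy $\langle uv_1,v_2\rangle=\langle v_1,uv_2\rangle$ for $v_c\in M_c$. The moment map is
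$$\mu:\cU\to\cV,\qquad\mu(u)=u^2.$$

Two elements of $\cU$, or of $\cV$, are conjugate under $H$ if and only if they have the same graded Jordan strings [DW]. The orbits in $\cV_c$ correspond to the $L$-parameters with infinitesimal parameter $\lambda_c$: a string in $M_{c,\rho}$ from degree $x$ to degree $y$ gives a summand $\rho[x,y]$.

\subsection{The generic fibre}

Suppose in this paragraph that $\lambda_1,\lambda_2$ come from tempered $L$-parameters. These correspond to the open orbit of $\cV$; let $\xi$ be a point of it. The space $M$ is the direct sum of the subspaces
$$\bigoplus_{x\in\mathbb Z}M_{c,\rho}[x]\ \oplus\bigoplus_{x\in\frac12+\mathbb Z}M_{3-c,\rho}[x],$$
which we call \emph{lines}. They are stable under $\cU$. Call a line \emph{orthogonal} if $M_{c,\rho}$ has a symmetric form. There is one such line for each self-dual $\rho$.

On each line the strings of $\xi$ are centred at $0$. Let $m_b$ be the number of those of length $b$, and define $d_k$ as in the introduction. Let $\mathcal A$ be the component group of the stabilizer $H_\xi$. Its characters are the families of signs $e_b$, with $m_b>0$, on the orthogonal lines. The \emph{pure cohomology} of a smooth variety is $\bigoplus_kW_kH^k$.

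\begin{lem}
The fibre $\mu^{-1}(\xi)$ is non-empty if and only if $d_k\geqslant 0$ for all $k$ on all lines. It is then a single $H_\xi$-orbit. A character $e$ of $\mathcal A$ occurs in its pure cohomology if and only if, on each orthogonal line, $\{k:d_k>0,\ e_ke_{k+1}=-1\}$ is a sparse subset of $I_\rho$. It then occurs once.
\end{lem}

\pf We may work on one line. A string of $u$ splits into two strings of $u^2$, whose ends differ by $1/2$. If both are centred, the string of $u$ is centred, of length $2k+1$, and they have lengths $k$ and $k+1$. So $u^2$ is conjugate to $\xi$ if and only if $u$ consists of $d_k$ centred strings of length $2k+1$ for each $k$, because the $d_k$ are the solution of $m_b=d_{b-1}+d_b$. Such a $u$ exists if all $d_k\geqslant0$. (On a self-dual line that is not orthogonal, the $m_b$ and hence the $d_k$ are even.) It is unique up to $H$.

Let $G(n)$ be $O(n)$ on an orthogonal line, $Sp(n)$ on another self-dual line, and $GL(n)$ otherwise. The stabilizers of $\xi$ and $u$ have Levi factors $G=\prod_{b\geqslant1} G(m_b)$ and $G_u=\prod_{k\geqslant0} G(d_k)$. The embedding is given by $G(d_{b-1})\times G(d_b)\subset G(m_b)$. The fibre has the same cohomology as $G/G_u$.

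By descending induction on $k$, the map $\pi_0(G_u)\to\pi_0(G)$ is injective. So each component of $G/G_u$ is isomorphic to $G^0/G_u^0$, which is a $G^0$-torsor over $BG_u^0$. Its pure cohomology is therefore
$$H^*(BG_u^0)\big/\big(H^{>0}(BG^0)\big).$$
Let $p_k$ be the total Chern class of the standard representation of $G(d_k)$. In this quotient $p_{b-1}p_b=1$ for all $b\geqslant1$, and $p_k=1$ for large $k$. Hence all $p_k=1$. On a line that is not orthogonal the quotient is thus $\C$.

On an orthogonal line there remain the Euler classes $\varepsilon_k$ of the groups $SO(d_k)$ with $d_k$ even and positive, and $\varepsilon_k^2=0$. Put $\varepsilon_k=1$ if $d_k=0$ and $\varepsilon_k=0$ if $d_k$ is odd. The remaining relations come from the Euler classes of the $SO(m_b)$. They say that $\varepsilon_{b-1}\varepsilon_b=0$ whenever $m_b>0$. So the quotient has a basis formed by the products $\prod_{k\in J}\varepsilon_k$, with $J$ a sparse subset of $I_\rho$. The group $\pi_0(G_u)$ acts on such a product by $\prod_{k\in J}\det_k$.

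The pure cohomology of $G/G_u$ is induced from this representation of $\pi_0(G_u)$. The restriction of $e$ to $O(d_k)$ is $\det_k$ exactly when $e_ke_{k+1}=-1$. We conclude by Frobenius reciprocity. $\blacksquare$

\subsection{Perverse sheaves and representations}

All complexes are equivariant, with complex coefficients. Weights are those of mixed Hodge modules [Sa], on finite-dimensional approximations of the classifying spaces. We recall the results of Lusztig ([L2], [L3]), in the form extended to disconnected groups in [So].

The cuspidal sheaves live on the spaces $\cV^0$ attached to parameters as in 1.2(1). They are given by the local systems on the open orbit whose signs alternate as in 1.2(1). They are clean: the extensions by $!$ and by $*$ agree.

Let $\cC$ be one of them and $\bi$ a word. Add the letters of $\bi$ and their duals to the graded space $M^0$ of $\cC$, to get a space $M$. The word defines a graded isotropic flag in each $M_c$. Let $P\subset H$ be the stabilizer of these flags and $\cV_\bi\subset\cV$ the subspace that preserves them. Let $L_\bi$ be the direct image, under $H\times^P\cV_\bi\to\cV$, of the pull-back of $\cC$. It is pure of weight $0$.

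\vspace{2mm}
(1) Every simple perverse sheaf on $\cV$ is, up to shift, a summand of some $L_\bi$, for a unique $\cC$. There are no extensions between sheaves belonging to different $\cC$.

\vspace{2mm}
(2) The completion $A'_\ka$ of $\Ext^*_H(\bigoplus L_\bi,\bigoplus L_\bi)$ is isomorphic to $\mathbb H_\ka$, with the numbers $k_{c,\rho}$ of 1.2(2). The variable $z_p$ corresponds to the Chern class of the $p$-th quotient of the flag ([So], Theorems A and B).

\vspace{2mm}
Together with 1.3(1), this gives a bijection $\pi\mapsto\cS_\pi$ from the irreducible representations with infinitesimal parameter $\lambda_c$ to the simple perverse sheaves on $\cV_c$. It depends on a matching of the supercuspidal representations with the cuspidal sheaves that have the same parameter, and on the sign automorphisms. Changing these choices twists $\cS_\pi$ by a character of $\pi_0(H_c)$.

\vspace{2mm}
(3) The support of $\cS_\pi$ is the closure of the orbit of the $L$-parameter of the Aubert dual of $\pi$.
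\vspace{2mm}

Indeed, the Fourier transform of $\cS_\pi$, on the endomorphisms of degree $-1$, is supported on the closure of the orbit of the $L$-parameter of $\pi$. This holds because both parametrizations respect the Langlands classification ([L2], [So]), and a tempered parameter is determined by its infinitesimal parameter. The Fourier transform realizes the Iwahori--Matsumoto involution [EM], which is Aubert duality.

\section{Induction and equivariant homology}

Put $K=\mu_!\C_{\cU}$. Primes will denote the same objects for smaller graded spaces.

\subsection{The cuspidal case}

\begin{lem}
For each $t$ there is exactly one cuspidal sheaf $\cC^t$ with parameters $\varphi^t$ such that $\Ext_H^*(K,\cC^t)\neq0$. This space has dimension one, and its weight equals its degree. For every other cuspidal sheaf $\cC$, one has $\Ext_H^*(K,\cC)=0$.
\end{lem}

\pf Here all $m_b\leqslant1$, so the group $G$ of 4.2 is finite. By cleanness, $\Ext_H^*(K,\cC)=\Hom_{\mathcal A}(H_c^*(\mu^{-1}(\xi)),\cC_\xi)$. The fibre is a disjoint union of affine spaces, so all its cohomology is pure. Let $t$ be the largest $b$ with $m_b=1$ on a line. If $t\geqslant2$, the condition $d_{t-2}\geqslant0$ forces $m_{t-1}=1$. So the fibre is non-empty exactly when the parameters are of the form $\varphi^t$.

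Then $d_k=1$ for $k=t-1,t-3,\ldots$, the other $d_k$ vanish, and $I_\rho=\emptyset$. By Lemma 4.2.1 we need $e_t=e_{t-1}$, $e_{t-2}=e_{t-3}$, and so on. Cuspidality says that $e_{2i}=(-1)^i$ and that the $e_{2i+1}$ alternate. These conditions have exactly one solution. $\blacksquare$

\subsection{The four properties}

Fix $\cC=\cC^t$, and let $Q'(\bi)$ be the completion of $\Ext_H^*(K,L_\bi)$.

\begin{prop}
The group $\Ext^k_H(K,L_\bi)$ is pure of weight $k$, and the $A'_\ka$-modules $Q'_\ka$ satisfy (Q1)--(Q4).
\end{prop}

\pf We omit shifts and Tate twists. (Q1) is Lemma 5.1.1.

Let $j=(c,\rho,x)$ be an initial letter. Let $f\in M_{c,\rho}[x]$ span the first step of the flag, and put $M'=f^\perp/f$. Then $L_{j\bi'}=\Ind_jL_{\bi'}$, where $\Ind_j$ is Lusztig's induction from $\cV'$ to $\cV$. For any complex $L'$ on $\cV'$, adjunction and base change give
$$\Ext_H^*(K,\Ind_jL')=H^*_{P_f}(Z,q^!L'),\qquad Z=\{u\in\cU:u^2f=0\}.$$
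Here $P_f$ is the stabilizer of $\C f$, and $q(u)$ is the endomorphism of $M'$ induced by $u^2$.

The closed subset $\{uf=0\}$ of $Z$ is a vector bundle over $\cU'$. It contributes $\Ext^*(K',L')[z]$.

On its complement, $f'=uf$ is a non-zero vector in position $j^+$. It is killed by $u$, hence isotropic. The group $P_f$ permutes such vectors transitively. Fix one, and put $Z_1=\{u:uf=f',\ uf'=0\}$, $M''=f'^\perp/f'$ (inside $M'$), and $\cV'_{f'}=\{\xi'\in\cV':\xi'f'=0\}$. The stabilizer of $Z_1$ has Levi factor $\mathbb G_m\times H''$.

\vspace{2mm}
(1) The natural map $Z_1\to\cU''\times_{\cV''}\cV'_{f'}$ is a trivial bundle of affine spaces.
\vspace{2mm}

Choose graded splittings, and let $u''\in\cU''$. Suppose first that $\rho$ is not self-dual. An element $u\in Z_1$ above $u''$ is given by its components $a:M''\to\C f$ and $b:M''\to\C f'$. The extra coordinate of its image is $a+bu''$, which proves (1).

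Suppose that $\rho$ is self-dual, and let $f^*,f'^*$ be the vectors dual to $f,f'$. Then $u$ is given by the components $a,b\in M''$ of $uf'^*$ and $uf^*$, and by the coefficient $y$ of $f$ in $uf'^*$, which exists only if $x=0$. The extra coordinates of the image are those of $u^2f'^*$. Its component in $M''$ is $\pm b+u''a$. Its coefficient of $f'$ is a coordinate only if $x=0$ and $M_{c,\rho}$ has a symmetric form, and it is then $\pm2y\pm\langle a,a\rangle$. This proves (1).

Let $\Res$ be the $!$-restriction to $\cV'_{f'}$ followed by the direct image to $\cV''$. It is right adjoint to $\Ind_{j^+}$. By (1), the open part of $Z$ contributes
$$T(L')=\Ext^*_{\mathbb G_m\times H''}(K'',\Res L').$$
Lusztig's restriction formula [L3] says:

\vspace{2mm}
(2) $\Res L_{\bi'}$ is a successive extension of the pure complexes $L_{\bi'\setminus p}$, one for each position $p$ and each sign such that the letter at $p$ is $\pm j^+$. On this piece $z=\pm z_p$.
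\vspace{2mm}

(One stratifies the flag variety by the position of $f'$ relative to the flag. The stratum where $f'$ survives in $M^0$ contributes nothing, by cuspidality.)

By induction on the length of the words, all the terms of the long exact sequences given by (2) and by the partition of $Z$ have weight equal to their degree. So all connecting maps vanish. This proves purity, and gives the sequence and the filtration of (Q2).

The extensions in (2) split, by purity. So $\Ind_{j^+}\Res L_{\bi'}$ is a sum of shifted complexes $L_{j^+\bi''}$. The adjunction map from it to $L_{\bi'}$ becomes a split surjection after applying $\Res$. Hence $T$ is generated by $1_{j^+}T$, and (Q2) holds.

For (Q3), write $\Ext^*_H(K,L_\bi)$ as the equivariant homology of $\mu^{-1}(\cV_\bi)$ with coefficients in $\cC$. We apply the localization theorem to the torus whose characters are the $z_p$. Its fixed locus is $\cU^0$. If $p,p'$ have different colours, the fixed locus of the subtorus $z_p=\pm z_{p'}$ is a vector bundle of rank at most one over $\cU^0$. In both cases the localized module is free of rank one, by (Q1).

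Lemma 2.1.1 now applies. For a shuffle $w$, let $\cU_w$ be the space of $u$ that preserve the flag of $M$ defined by $w$. It is a vector bundle over $\cU^0$. By construction, $f'_w$ is the direct image from $\cU_w$ of the pull-back of the generator of $Q'(\emptyset)$.

Let $\alpha_s(\bi)=-k_s\ne0$. The flag varieties of $\bi$ and $s\bi$ coincide, and $\cV_\bi$ is a hyperplane in $\cV_{s\bi}$. We get a Gysin map $\gamma:L_\bi\to L_{s\bi}$ and a restriction map $\gamma'$ in the other direction. Both are $s$-semilinear, and $\gamma'\gamma$ acts on $Q'(\bi)$ by a non-zero multiple of $\alpha_s+k_s$. Choose $w$ so that the two exchanged letters are adjacent, or so that the letter whose sign changes is the last one with its $\rho$.

For a transposition, $\cU_w=\cU_{sw}$, since $u$ has no component between two letters of the same colour. For a sign change, $\cU_w$ is defined in $\cU_{sw}$ by the vanishing of the component of $u$ from $M^0_{3-c,\rho}[k_s-1/2]$ to the added vector of degree $k_s$. That space has dimension $1$ if $2k_s=t_\rho$, and $0$ if $2k_s=t_\rho+1$. In all cases
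$$\gamma f'_w=\pm(\alpha_s-k_s)^\delta f'_{sw}.$$
If $\delta=1$ it follows that $\gamma'f'_{sw}$ is a non-zero constant multiple of $f'_w$. Since $f'_w$ and $f'_{sw}$ generate the localized modules, (Q4) holds. $\blacksquare$

\section{A formula for the multiplicity}

\subsection{The formula}

We make the choices left open in 4.3 for pairs, one cuspidal support at a time. We match the distinguished supercuspidal pair with parameters $\varphi^t$ with $\cC^t$. By Propositions 2.2.1, 3.2.1 and 5.2.1, we can then choose $A_\ka\simeq A'_\ka$ so that $Q_\ka\simeq Q'_\ka$. The other choices are arbitrary. We obtain a bijection $(\pi,\sigma)\mapsto\cS_{\pi,\sigma}$ onto the simple perverse sheaves on $\cV$. The sheaf $\cS_{\pi,\sigma}$ is the twist of $\cS_\pi\boxtimes\cS_\sigma$ by a character of $\pi_0(H)$.

The complex $K$ has weights $\leqslant0$. Put
$$\cP^k=\mathrm{Gr}^W_k\,{}^pH^k(K),\qquad\cP=\bigoplus_k\cP^k,\qquad K^\natural=\bigoplus_k\cP^k[-k].$$

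\begin{lem}
There is a morphism $K\to K^\natural$ that induces the natural projections on perverse cohomology. Over any $H$-stable open subset of $\cV$, if $L$ is pure of weight $0$, every element of $W_k\Ext^k_H(K,L)$ factors through it.
\end{lem}

\pf Extend $\mu$ to a proper map $\bar\mu$ on a smooth $H$-variety. The cone of $K\to\bar\mu_*\C$ has weights $\leqslant0$. So the kernel of this map on ${}^pH^k$ is exactly $W_{k-1}$. The pure complex $\bar\mu_*\C$ is semisimple, and we compose with a projection onto $K^\natural$. The fibre $K_-$ of $K\to K^\natural$ has weights $\leqslant-1$. Hence $\Ext_H^k(K_-,L)$ has weights $>k$, which gives the second assertion. $\blacksquare$

\begin{prop}
For irreducible $\pi$ and $\sigma$, $m(\pi,\sigma)$ is the multiplicity of $\cS_{\pi,\sigma}$ in $\cP$.
\end{prop}

\pf Let $\cC$ be the cuspidal sheaf to which $\cS_{\pi,\sigma}$ belongs, and $L=\bigoplus L_\bi$. If $\cC$ is none of the $\cC^t$, then $\Ext^*_H(K,L)=0$ by Lemma 5.1.1 and the exact sequences of 5.2. In all cases, therefore, $\Ext_H^k(K,L)$ is pure of weight $k$. By the lemma,
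$$\Ext^*_H(K^\natural,L)\to\Ext^*_H(K,L)$$
is surjective. The source is a projective module over $\Ext_H^*(L,L)$. Its radical consists of the morphisms that vanish on perverse cohomology, and its multiplicities modulo the radical are those of $\cP$. The kernel lies in the radical, because $K\to K^\natural$ is surjective on perverse cohomology. So the multiplicity of $\cS_{\pi,\sigma}$ in $\cP$ is that of the corresponding simple module in the cosocle of $\Ext_H^*(K,L)$. This is $m(\pi,\sigma)$, by 3.2(1) and the isomorphism $Q_\ka\simeq Q'_\ka$. $\blacksquare$

\subsection{Proof of Theorem 3}

Let $(\pi,\sigma)$ be distinguished, and let $\mathcal O$ be the open orbit in the support of $\cS=\cS_{\pi,\sigma}$. There is a morphism from $K$ to a shift of $\cS$ that is surjective on perverse cohomology. It stays non-zero on the complement of $\overline{\mathcal O}\setminus\mathcal O$. There $\cS$ is a direct image from the closed subset $\mathcal O$, so the restriction of $K$ to $\mathcal O$ is non-zero. Hence $\mathcal O$ contains a point $u^2$.

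Each Jordan string of $u$ splits into a string of $u^2$ in $M_1$ and a string of $u^2$ in $M_2$, one of which may be empty. Their ends differ by $1/2$. The theorem follows from 4.3(3). $\blacksquare$

\section{Co-tempered packets}

We prove Theorem 1. Let $\psi_1,\psi_2$ be co-tempered. Exchanging the two factors $SL_2$ gives tempered parameters, so we are in the situation of 4.2. By 4.3(3), $\Pi_{\psi_1}\times\Pi_{\psi_2}$ consists of the pairs for which $\cS_{\pi,\sigma}$ has support $\cV$. These sheaves correspond to the characters $e$ of $\mathcal A$, and this is the labelling used in the theorem.

On the open orbit, $\cP$ is the local system with fibre $\bigoplus_k\mathrm{Gr}^W_kH^k_c(\mu^{-1}(\xi))$. By Poincar\'e duality this space is dual to the pure cohomology of $\mu^{-1}(\xi)$. So by Proposition 6.1.1, the multiplicity of the member labelled $e$ is the multiplicity of $e$ in this pure cohomology.

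The pair $(\psi_1,\psi_2)$ is relevant exactly when $d_k\geqslant0$ on all lines. Indeed $d_k$ must be the number of matched pairs $(S_k,S_{k+1})$ for $k\geqslant1$, and $d_0$ the number of discarded summands. Lemma 4.2.1 now shows that no member is distinguished if the pair is not relevant, and gives the first assertion of the theorem if it is.

Finally, on an orthogonal line each character of $\pi_0(G_u)$ has $2^{\#\{b:m_b>0\}-\#\{k:d_k>0\}}$ extensions to $\pi_0(G)$. This gives the formula for $m(\psi_1,\psi_2)$. $\blacksquare$

\section{Packets related by descent}

\subsection{Microlocal packets}

Let $\psi_c$ be an Arthur parameter with infinitesimal parameter $\lambda_c$. The raising operator of Arthur's $SL_2$ is an element $\xi_c\in\cV_c$. The lowering operator $y_c$ of the other $SL_2$ has degree $-1$ and commutes with $\xi_c$. Through the trace form, $(\xi_c,y_c)$ is a point of $T^*\cV_c$.

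The microlocal packet $\Pi_{\psi_c}$ is the set of $\pi$ such that this point lies in the singular support of $\cS_\pi$. This is the definition of [V], transported by the Fourier transform. It does not depend on the choices in 4.3, since a twist by a character does not change singular supports.

\subsection{The distinguished pairs of minimal rank}

Let $\psi_1,\psi_2$ be as in Theorem 2. Let $\cV_1^\circ\subset\cV_1$ be the open set on which each component $M_{1,\rho}[x-\frac12]\to M_{1,\rho}[x+\frac12]$ has rank at least $\dim M_{2,\rho}[x]$. Let $Y\subset\cV_1^\circ$ be the smooth closed subset where equality holds for all $\rho$ and $x$. It contains $\xi_1$.

The preimage $\cU^\circ$ of $\cV_1^\circ\times\cV_2$ consists of the $u$ for which $M_1\to M_2$ is surjective and $M_2\to M_1$ is injective. Write $\mu=(\mu_1,\mu_2)$ on $\cU^\circ$.

\vspace{2mm}
(1) The map $\mu_1:\cU^\circ\to Y$ is a principal $H_2$-bundle. The map $\mu_2:\cU^\circ\to\cV_2$ is smooth, and each of its non-empty fibres is a single $H_1$-orbit.
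\vspace{2mm}

Indeed, a point above $\xi\in Y$ is a graded isometry onto $M_2$ from $M_1/\ker\xi$, shifted by $1/2$ and given the form $\langle v,\xi v'\rangle$. For $\mu_2$, group the components of $u$ according to the space $M_{1,\rho}[x]$ that they enter or leave. If $\rho$ is self-dual, only $x\leqslant0$ is needed. Then $\mu_2$ is a product of maps of two kinds. One sends an injection into $M_{1,\rho}[x]$ and a surjection from it to their composite. The other, for self-dual $\rho$, sends an injection into $M_{1,\rho}[0]$ to the pull-back of the form. Both are submersions. Their fibres are single orbits, by linear algebra and by Witt's theorem respectively. This proves (1).

Let $\cS$ be a simple perverse sheaf on $\cV_2$ whose support meets the image of $\mu_2$. By (1), $\mu_2^*\cS$ is a shifted simple $H$-equivariant perverse sheaf. So there is a unique simple perverse sheaf $\cS^+$ on $\cV_1$ whose restriction to $\cV_1^\circ$ is supported on $Y$ and satisfies $\mu_1^*\cS^+\simeq\mu_2^*\cS$ up to shift.

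\begin{prop}
The simple summands of $\cP$ whose support meets $\cV_1^\circ\times\cV_2$ are exactly the $\cS^+\boxtimes\cS$.
\end{prop}

\pf We work over $\cV_1^\circ\times\cV_2$, where $K$ is supported on $Y\times\cV_2$. Let $\cS_1$ and $\cS$ be simple perverse sheaves on $Y$ and $\cV_2$. They are Verdier self-dual, as all component groups are products of groups of order $2$. Let $r_1,r_2$ be the relative dimensions of $\mu_1,\mu_2$, and $k_0=-r_1-r_2$. By adjunction,
$$\Ext_H^{k_0+i}(K,\cS_1\boxtimes\cS)=\Ext_H^i(\mu_2^*\cS[r_2],\mu_1^*\cS_1[r_1]).$$
Both complexes on the right are perverse, so this group vanishes for $i<0$.

Let $\kappa:K\to\cS^+\boxtimes\cS[k_0]$ correspond to the identity. Any element of the group above is $\kappa$ followed by a morphism $\cS^+\to\cS_1[i]$. So it vanishes on perverse cohomology unless $i=0$ and $\cS_1=\cS^+$. Thus no other sheaves occur in $\cP$.

Conversely, $\kappa$ has the lowest possible weight, since the identity has weight $0$. By Lemma 6.1.1 it factors through $K^\natural$. If $\cS^+\boxtimes\cS$ were not a summand of $\cP$, then $\kappa$ would be a sum of morphisms factoring through complexes $\cS'[k]$, with $\cS'$ simple perverse and $k<k_0$. All morphisms $K\to\cS'[k]$ with $k<k_0$ are zero, whereas $\kappa\ne0$. $\blacksquare$

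\subsection{Proof of Theorem 2}

If $\pi\in\Pi_{\psi_1}$, the support of $\cS_\pi$ contains $\xi_1$, so it meets $\cV_1^\circ$. By Propositions 6.1.1 and 8.2.1, the distinguished members of $\Pi_{\psi_1}\times\Pi_{\psi_2}$ correspond to the sheaves $\cS^+\boxtimes\cS$ with $(\xi_2,y_2)\in SS(\cS)$ and $(\xi_1,y_1)\in SS(\cS^+)$. It remains to show that, whenever the first condition holds, $\cS^+$ is defined and the second condition holds.

The raising operator of $S_{b+1}$ factors as $S_{b+1}\twoheadrightarrow S_b\hookrightarrow S_{b+1}$, and the composite in the other order is a raising operator of $S_b$. Tensor these maps with the identity of $S_a$, add over the summands of $\psi_2$, and extend by zero on $\varphi$. After rescaling, we get $u\in\cU^\circ$ with $u^2=(\xi_1,\xi_2)$ that commutes with $y_1\oplus y_2$. In particular $\xi_2$ is in the image of $\mu_2$, so $\cS^+$ is defined.

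The commutation relation says that the differentials at $u$ of the functions $\mathrm{tr}(y_1\mu_1)$ and $\mathrm{tr}(y_2\mu_2)$ are equal. Both $\mu_1:\cU^\circ\to Y$ and $\mu_2$ are smooth, and $Y$ is smooth and closed in $\cV_1^\circ$. So each of the two conditions says that this common covector lies in the singular support of $\mu_1^*\cS^+\simeq\mu_2^*\cS$. They are therefore equivalent, and $m(\psi_1,\psi_2)=|\Pi_{\psi_2}|$. $\blacksquare$

\bigskip
\noindent{\bf Bibliography}
\bigskip

{\small\setlength{\parindent}{0pt}\setlength{\parskip}{2pt}

[AGRS] A. Aizenbud, D. Gourevitch, S. Rallis, G. Schiffmann: {\it Multiplicity one theorems}, Ann. of Math. 172 (2010)

[AGIKMS] H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez, S. W. Shin: {\it Local intertwining relations and co-tempered A-packets of classical groups}, arXiv:2410.13504

[AMS] A.-M. Aubert, A. Moussaoui, M. Solleveld: {\it Affine Hecke algebras for classical $p$-adic groups}, arXiv:2211.08196

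[BZSV] D. Ben-Zvi, Y. Sakellaridis, A. Venkatesh: {\it Relative Langlands duality}, preprint 2024

[BZ] I. Bernstein, A. Zelevinsky: {\it Induced representations of reductive $p$-adic groups I}, Ann. Sci. ENS 10 (1977)

[BP1] R. Beuzart-Plessis: {\it La conjecture locale de Gross-Prasad pour les repr\'esentations temp\'er\'ees des groupes unitaires}, M\'em. SMF 149 (2016)

[BP2] R. Beuzart-Plessis: {\it Endoscopie et conjecture locale raffin\'ee de Gan-Gross-Prasad pour les groupes unitaires}, Compos. Math. 151 (2015)

[Bo] P. Boisseau: {\it Distinction of unramified representations and relative Langlands duality}, arXiv:2612.33428

[CCW] R. Chen, J. Q. Chong, C. Wang: {\it Non-tempered Gan--Gross--Prasad conjecture for classical groups: the Bessel case}, arXiv:2611.20494

[CFMMX] C. Cunningham, A. Fiori, A. Moussaoui, J. Mracek, B. Xu: {\it Arthur packets for $p$-adic groups by way of microlocal vanishing cycles of perverse sheaves, with examples}, Mem. AMS 276 (2022)

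[C+] C. Cunningham, A. Hazeltine, B. Liu, C.-H. Lo, M. Ray, B. Xu, J. Sch\"urmann: {\it Geometrization of Kottwitz-Shelstad transfer and Vogan's conjecture on local Arthur packets}, arXiv:2611.03342

[DW] H. Derksen, J. Weyman: {\it Generalized quivers associated to reductive groups}, Colloq. Math. 94 (2002)

[EM] S. Evens, I. Mirkovi\'c: {\it Fourier transform and the Iwahori-Matsumoto involution}, Duke Math. J. 86 (1997)

[GGP1] W. T. Gan, B. Gross, D. Prasad: {\it Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups}, Ast\'erisque 346 (2012)

[GGP2] W. T. Gan, B. Gross, D. Prasad: {\it Branching laws for classical groups: the non-tempered case}, Compos. Math. 156 (2020)

[H] V. Heiermann: {\it Local Langlands correspondence for classical groups and affine Hecke algebras}, Math. Z. 287 (2017)

[JZ] D. Jiang, L. Zhang: {\it Arthur parameters and cuspidal automorphic modules of classical groups}, Ann. of Math. 191 (2020)

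[KMSW] T. Kaletha, A. M\'inguez, S. W. Shin, P.-J. White: {\it Endoscopic classification of representations: inner forms of unitary groups}, arXiv:1409.3731

[L1] G. Lusztig: {\it Affine Hecke algebras and their graded version}, J. AMS 2 (1989)

[L2] G. Lusztig: {\it Cuspidal local systems and graded Hecke algebras}, I, Publ. Math. IHES 67 (1988); II, CMS Conf. Proc. 16 (1995); III, Represent. Theory 6 (2002)

[L3] G. Lusztig: {\it Study of perverse sheaves arising from graded Lie algebras}, Adv. Math. 112 (1995)

[Moe] C. M{\oe}glin: {\it Classification et changement de base pour les s\'eries discr\`etes des groupes unitaires $p$-adiques}, Pacific J. Math. 233 (2007)

[MVW] C. M{\oe}glin, M.-F. Vign\'eras, J.-L. Waldspurger: {\it Correspondances de Howe sur un corps $p$-adique}, Springer LN 1291 (1987)

[MW] C. M{\oe}glin, J.-L. Waldspurger: {\it La conjecture locale de Gross-Prasad pour les groupes sp\'eciaux orthogonaux: le cas g\'en\'eral}, Ast\'erisque 347 (2012)

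[Mok] C. P. Mok: {\it Endoscopic classification of representations of quasi-split unitary groups}, Mem. AMS 235 (2015)

[Sa] M. Saito: {\it Mixed Hodge modules}, Publ. RIMS 26 (1990)

[So] M. Solleveld: {\it Graded Hecke algebras, constructible sheaves and the $p$-adic Kazhdan--Lusztig conjecture}, arXiv:2106.03196

[V] D. Vogan: {\it The local Langlands conjecture}, Contemp. Math. 145 (1993)

}
\end{document}
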